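# Shapes of polyhedral manifolds and the Alexandrov–Fenchel inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Thurston's geometric structure on the space of shapes of polyhedra to all dimensions. On a closed oriented $d$-manifold $M$, the Euclidean cone-metrics with a given singular locus and given cone angles less than $2\pi$ form a manifold. It has linear coordinates in which the volume is a polynomial of degree $d$. We prove that the Hessian of this polynomial is non-degenerate and has exactly $1+b_2(M)$ positive eigenvalues.

For $b_2(M)=0$ we obtain intrinsic Brunn–Minkowski and Alexandrov–Fenchel inequalities. The spaces of shapes of the 3-sphere carry families of real hyperbolic structures. Those of $\mathbb{CP}^n$ carry a canonical complex hyperbolic structure, which for $n=1$ is Thurston's.

## Introduction

### Motivation

Thurston [Thu98] studied flat metrics on the 2-sphere with prescribed cone angles less than $2\pi$. His construction rests on two facts: these metrics have linear coordinates, and the area is a Hermitian form with one positive square. Bavard and Ghys [BG92] found the counterpart for convex polygons, whose doubles are special cone-spheres. Fillastre and Izmestiev [FI17] passed from polygons to convex polytopes of any dimension. There the coordinates are support numbers, and the signature comes from the Alexandrov–Fenchel inequalities.

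This leaves open the higher-dimensional version of Thurston's own construction. Its objects should be polyhedral manifolds of nonnegative curvature, among which doubles and boundaries of polytopes are very special. Two difficulties appear above dimension two. The holonomy group is in general non-abelian, so there is no evident reason for the cone angles to determine it. And there is no ambient space, hence no support function and no convex body to which the classical inequalities could be applied.

We show that both of Thurston's facts have analogues in every dimension. Here is an elementary consequence. Glue convex polytopes $P_1,\dots,P_m$ into a sphere of dimension $d\ge3$, with angle sums at most $2\pi$ around the faces of codimension two. Let $P_i'$ have the same normal fan as $P_i$, and assume that the $P_i'$ fit together in the same pattern. Then
$$\Big(\sum_i \operatorname{vol}(P_i+P_i')\Big)^{1/d}\ \ge\ \Big(\sum_i \operatorname{vol}P_i\Big)^{1/d}+\Big(\sum_i \operatorname{vol}P_i'\Big)^{1/d}. \tag{1}$$
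For the double of one polytope this is the Brunn–Minkowski inequality. Without the condition on the angles it is false.

### Outline of the paper

Section 1 constructs the space of shapes. We show that a deformation with constant cone angles has constant linear holonomy (Theorem 1.5), and derive linear coordinates from this (Theorem 1.7).

Section 2 contains the main result, Theorem 2.1: the Hessian of the volume is non-degenerate and has positive index $1+b_2(M)$. For $b_2(M)=0$ we deduce (1) and prove Alexandrov–Fenchel inequalities on an open convex cone of classes (Theorem 2.5), both with their equality cases.

Section 3 turns these signatures into geometry. Every space of shapes has a canonical Riemannian metric, which for $\mathbb{CP}^n$ is complex hyperbolic (Theorem 3.2). For rational homology 3-spheres, the Alexandrov–Fenchel inequalities hold on a whole component of the space of shapes and make it a real hyperbolic manifold (Theorem 3.1). For $d\ge4$ we obtain real hyperbolic structures only on certain parts of a component.

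### Related work

Our analytic tool is Cheeger's vanishing theorem [Che86], of which the Appendix gives a proof. Theorem 1.5 belongs to the circle of Stoker's problem. Infinitesimal results for cone-manifolds of dimension three are due to Mazzeo and Montcouquiol [MM11], and for convex polytopes see [WX22, Bi26, Win26]. The origins of the other ideas that we use are given in Section 4.

## 1. Shapes of polyhedral manifolds

### 1.1. Cone-metrics and their holonomy

Throughout, $M$ is a closed connected oriented PL manifold of dimension $d\ge2$. A *cone-metric* on $M$ is given by a triangulation $\mathcal T$ and edge lengths that make every simplex a non-degenerate Euclidean simplex. The *cone angle* at a $(d-2)$-simplex is the sum of the adjacent dihedral angles. Unless stated otherwise, **all cone angles are at most $2\pi$**.

Fix a cone-metric $g$. Its *singular locus* $\Sigma$ is the union of the closed $(d-2)$-simplices with angle less than $2\pi$. The complement $M\setminus\Sigma$ is a flat Riemannian manifold. Denote by $E$ its flat tangent bundle, by $\Gamma$ its fundamental group, and by $\rho\colon\Gamma\to SO(d)$ the linear holonomy. Let $G$ be the centralizer of $\rho$ in $SO(d)$.

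**Definition 1.1.** Consider the cone-metrics on $M$ with the same singular locus and the same cone angles as $g$. Two of them have the same *shape* if they are related by an orientation-preserving isometry that induces the trivial outer automorphism of $\Gamma$.

For a triangulation $\mathcal T$, let $\mathcal L(\mathcal T)$ be the set of edge length vectors that define such metrics. Give the set of shapes the finest topology for which the maps from all $\mathcal L(\mathcal T)$ are continuous. The *space of shapes* $C$ is the connected component of $g$.

An isometry of cone-metrics is conical near every point, hence PL. So two triangulations of the same shape can be compared on a common subdivision.

### 1.2. A Bochner formula

Fix a triangulation for $g$, and let $M^\circ$ be the complement of its $(d-2)$-skeleton. Derivatives are taken in the sense of distributions on $M^\circ$.

Let $\Lambda$ be the exterior algebra of $E\cong E^*$, with the Clifford multiplication $e\cdot\xi=e\wedge\xi-\iota_e\xi$. In a local parallel orthonormal frame,
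$$D:=d+\delta=\sum_i e_i\nabla_i.$$
Denote by $\mathcal D$ the smooth sections of $\Lambda$ with compact support in $M^\circ$, and by $B$ the $L^2$-closure of $\nabla\mathcal D$ in the space of $\Lambda$-valued 1-forms. For tensors of any type, $\Pi$ is the $L^2$-projection onto the parallel ones.

The $\varepsilon$-neighborhood of the skeleton has volume $O(\varepsilon^2)$. Logarithmic cutoffs therefore give compactly supported functions $0\le\eta_k\le1$ on $M^\circ$ with $\eta_k\to1$ and $\|d\eta_k\|_{L^2}\to0$. This implies the first two of the following facts.

* **(F1)** If $\beta$ is a $(d-1)$-form in $L^2$ with $d\beta\in L^1$, then $\int d\beta=0$.
* **(F2)** If $\xi$ and $\nabla\xi$ are bounded, then $\nabla\xi\in B$.
* **(F3)** Every form in $B$ is exact on $M^\circ$.

The third holds by Poincaré duality, because a form in $B$ pairs to zero with every closed compactly supported $\Lambda$-valued $(d-1)$-form.

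**Theorem 1.2** (Cheeger [Che86]). *Every $L^2$ section $\varphi$ of $\Lambda$ with $D\varphi=0$ on $M^\circ$ is parallel. Equivalently, $D\mathcal D$ is dense in the orthogonal complement of the parallel forms.*

**Corollary 1.3** (Cheeger). *The parallel $k$-forms represent $H^k(M;\mathbb R)$ isomorphically.*

*Proof.* Compute cohomology with piecewise polynomial forms. A non-zero parallel form is closed and pairs non-trivially with its Hodge dual, so it is not exact. If $\kappa$ is closed, then $\kappa-\Pi\kappa$ is orthogonal to $\delta\mathcal D$. By Theorem 1.2 it lies in the closure of $d\mathcal D$. It thus pairs to zero with all closed forms, and so it is exact. ∎

For a $\Lambda$-valued 1-form $b\in L^2$ put $b_i=b(e_i)$, $c(b)=\sum_i e_ib_i$, and
$$Q(b):=\|b\|^2-\|c(b)\|^2=\int\sum_{i\ne j}\langle b_i,e_ie_jb_j\rangle .$$
Integration by parts shows that the associated bilinear form satisfies $Q(\nabla\xi,b)=0$ whenever $\xi\in\mathcal D$ and $b$ is closed. In particular,
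$$\|\nabla\xi\|=\|D\xi\|\quad\text{for }\xi\in\mathcal D. \tag{2}$$

**Lemma 1.4.** *Let $b\in L^2$ be closed. Write $b=\Pi b+b'+b''$, where $b''\in B$ and $b'$ is orthogonal to $B$ and to the parallel forms. Then*
$$Q(b)=Q(\Pi b)+\|b'\|^2 .$$

*Proof.* The form $b'$ is closed. It is also coclosed, being orthogonal to $B$. Hence
$$Dc(b')=-\sum_i\nabla_ib_i'+\sum_{i<j}e_ie_j(\nabla_ib'_j-\nabla_jb'_i)=0,$$
and $c(b')$ is parallel by Theorem 1.2. Since $c$ is a parallel bundle map, $c(b')$ is also orthogonal to all parallel forms. So $c(b')=0$, and $Q(b)=Q(\Pi b+b')=Q(\Pi b)+\|b'\|^2$. ∎

### 1.3. Cone angles and the linear holonomy

**Theorem 1.5.** *The conjugacy class of the linear holonomy is constant on $C$.*

*Proof.* The set $\mathcal L(\mathcal T)$ is real analytic, so it is locally connected by piecewise smooth paths. An orthogonal representation is determined up to $O(d)$-conjugacy by its character, and a path in an $O(d)$-orbit stays in one $SO(d)$-orbit. It therefore suffices to show that, along a smooth path $g_t$ in $\mathcal L(\mathcal T)$, the character has zero derivative at $t=0$. We may assume $g_0=g$.

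*Step 1: the variation as a closed form.* For each $d$-simplex $\sigma$ choose a smooth family of oriented linear isometries $f_\sigma(t)\colon(T\sigma,g_t)\to\mathbb R^d$. For adjacent $\sigma,\tau$ there is a unique $R_{\tau\sigma}(t)\in SO(d)$ with $R_{\tau\sigma}f_\sigma=f_\tau$ on the common facet. The holonomy along a loop is a product of these matrices.

Identify $T\sigma$ with $T\tau$ by parallel transport at $t=0$, and put
$$A_\sigma=f_\sigma^{-1}\dot f_\sigma,\qquad \xi_{\tau\sigma}=f_\tau^{-1}\dot R_{\tau\sigma}f_\sigma .$$
Then $\xi_{\tau\sigma}$ is skew, and $A_\tau-A_\sigma=\xi_{\tau\sigma}$ on vectors tangent to the facet. Rotating the frames $f_\sigma$ adds skew endomorphisms $\zeta_\sigma$ to the $A_\sigma$, and adds $\zeta_\tau-\zeta_\sigma$ to $\xi_{\tau\sigma}$.

Call a simplexwise smooth field $\zeta$ of skew endomorphisms *adapted* if $\zeta_\sigma-\zeta_\tau=\xi_{\tau\sigma}$ along every facet. We need an adapted field that is constant on each simplex. Given one, the frames can be chosen so that all $\dot R_{\tau\sigma}$ vanish, which proves the theorem.

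On the star of a $(d-2)$-simplex $F$ such a field $\zeta^F$ exists. Indeed, unfold the simplices around $F$, sending $TF$ to a fixed subspace. All matrices $R_{\tau\sigma}$ are then the identity except one. That one is the rotation by the cone angle, which does not depend on $t$.

Let $\lambda_v$ be the barycentric coordinates, and put
$$\mu_F=\prod_{v\in F}\lambda_v,\qquad \zeta=\frac{\sum_F\mu_F\zeta^F}{\sum_F\mu_F}.$$
This field is bounded and adapted on $M^\circ$. Let $a$ be its covariant derivative, taken simplex by simplex. Locally $\zeta$ is the sum of a Lipschitz field and a simplexwise constant one, so $a$ is closed.

If the coordinates of a point are ordered as $\lambda_0\ge\dots\ge\lambda_d$, then
$$\sum_F\mu_F\ge\lambda_0\cdots\lambda_{d-2},\qquad |d\mu_F|=O(\lambda_0\cdots\lambda_{d-3}).$$
Hence $|a|=O(1/\lambda_{d-2})$. The set $\{\lambda_{d-2}\le\varepsilon\}$ has volume $O(\varepsilon^3)$, so $a\in L^2$.

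The $E$-valued 1-form $A=A_\sigma+\zeta$ is bounded, and its tangential part is continuous across facets. Therefore
$$dA(e_i,e_j)=a_ie_j-a_je_i\quad\text{on }M^\circ. \tag{3}$$

*Step 2: the form $a$ is exact.* The right hand side of (3) defines a parallel isomorphism $E^*\otimes\mathfrak{so}(E)\to\Lambda^2E^*\otimes E$, as in the construction of the Levi-Civita connection. By (F1), $dA$ is orthogonal to all parallel tensors. Thus $\Pi a=0$.

View $a_i$ as the bivector $\sum_{k<l}(a_i)_{kl}\,e_k\wedge e_l$. The integrand of $Q(a)$ equals
$$\sum_{i,j,m}\big[(a_i)_{jm}(a_j)_{im}-(a_i)_{im}(a_j)_{jm}\big]=\frac12\sum\delta^{ijk}_{lmn}\,(a_i)_{lm}(a_j)_{nk},$$
where $\delta^{ijk}_{lmn}$ is the generalized Kronecker symbol. For $d=2$ this is zero. For $d\ge3$, equation (3) shows that it is a constant multiple of
$$a\wedge dA\wedge I^{d-3}=-d(a\wedge A\wedge I^{d-3}).$$
Here $I$ is the identity viewed as an $E$-valued 1-form, and $\Lambda^dE=\mathbb R$. By (F1), $Q(a)=0$.

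Lemma 1.4 now gives $a\in B$. By (F3), $a=\nabla\zeta'$ for a locally Lipschitz skew field $\zeta'$ on $M^\circ$. Then $\zeta-\zeta'$ is adapted and constant on each simplex. ∎

### 1.4. Linear coordinates

Let $H\subset H^1(M\setminus\Sigma;E)$ consist of the classes that vanish on $U\setminus\Sigma$ for some neighborhood $U$ of each point of $M$. This space depends only on $M$, $\Sigma$ and $\rho$. It replaces the space of support vectors modulo translations.

Denote open stars by $\operatorname{st}$. Let $Z$ be the space of Čech 1-cocycles of the cover $\{\operatorname{st}(v)\setminus\Sigma\}$. An element $z\in Z$ assigns to each oriented edge $uv$ a parallel vector field $z(uv)$ on $\operatorname{st}(uv)\setminus\Sigma$, so that
$$z(vu)=-z(uv),\qquad z(uv)+z(vw)=z(uw)\quad\text{for every triangle } uvw.$$
The first Čech cohomology of a cover consists of the classes that vanish on its members. Since stars are cones, $H$ is the quotient of $Z$ by the coboundaries $z(uv)=X_v-X_u$, where $X_v$ is parallel on $\operatorname{st}(v)\setminus\Sigma$.

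Let $A_z$ be the simplexwise constant $E$-valued 1-form that sends the edge $uv$ to $z(uv)$. On $\operatorname{st}(v)$ we have
$$A_z=\nabla Y_v,\quad\text{where } Y_v=\sum_w\lambda_wz(vw),\quad Y_u-Y_v=z(uv). \tag{4}$$
So $A_z$ is closed and represents the class $[z]$. If $z$ is a coboundary, then $A_z=\nabla\sum\lambda_vX_v$. Restriction from $M\setminus\Sigma$ to $M^\circ$ is injective on $H^1$. Hence (F2) and (F3) give
$$[z]=0\iff A_z\in B. \tag{5}$$

The edge vectors of $g$ form a cocycle $z_0$ with $A_{z_0}=I$. Put $x_0=[z_0]$. For $z$ near $z_0$, the lengths $|z(uv)|$ define a cone-metric $g_z$, and $A_z$ is a parallel isometry from its tangent bundle to $E$. Thus $g_z$ has linear holonomy $\rho$, and by continuity it has the same cone angles as $g$. The translation part of its holonomy is $[z]$.

**Lemma 1.6.** *For $z$ in a small convex neighborhood of $z_0$, the shape of $g_z$ depends only on $[z]$.*

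*Proof.* Any $g_z$ can play the role of $g$. So it suffices to add to $z_0$ the coboundary of one small parallel field $X\ne0$ on the star of one vertex $v$.

Extend $X$ to the tangent cone $K$ at $v$, which is an Alexandrov space of nonnegative curvature [BGP92]. The function $p\mapsto\langle X,p-v\rangle$ is piecewise linear with gradient $X$. The flow of $X$ preserves volume and the skeleton has codimension two, so almost every trajectory avoids the skeleton for all time. Along such a trajectory the function grows at the maximal possible rate, so the trajectory is a line. By Milka's splitting theorem [Mil67], $K=\mathbb R\times K'$, with $X$ tangent to the first factor.

Extend $\lambda_v$ by zero to $K$. For small $X$, the shear $p\mapsto p+\lambda_v(p)X$ is a homeomorphism supported in the star of $v$. It is isotopic to the identity through maps preserving $\Sigma$. Its differential is $I+X\otimes d\lambda_v=A_z$, so it is an isometry from $g_z$ to $g$. ∎

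For $z$ near $z_0$ the volume of $g_z$ equals
$$V(z):=\int_M\det A_z .$$
This is a homogeneous polynomial of degree $d$ on $Z$. By Lemma 1.6 it descends to $H$, and it is $G$-invariant.

By Theorem 1.5, the tangent bundle of any metric in $C$ can be identified with $E$, uniquely up to $G$. The translation part of the holonomy thus defines a continuous map $\operatorname{hol}\colon C\to H/G$.

**Theorem 1.7.** *The map $\operatorname{hol}$ is a local homeomorphism, and the $G$-orbits in its image are free. The space $C$ is a manifold of dimension $\dim H-b_2(M)$, on which the volume equals $V\circ\operatorname{hol}$.*

*Proof.* It suffices to work near $g$. By (5), $\Pi A_z$ depends only on $[z]$. For $\gamma\in G$ we have $\Pi A_{\gamma z_0}=\gamma$, so the orbit of $x_0$ is free. The Lie algebra of $G$ is the space of parallel 2-forms, so $\dim G=b_2(M)$.

Lemma 1.6 defines a continuous map $s\colon U\to C$ on a neighborhood $U$ of $x_0$, with $\operatorname{hol}(s(x))=Gx$. If $U$ is small, then $\gamma U$ meets $U$ only for $\gamma$ near the identity. As $g_{\gamma z}=g_z$, the map $s$ descends to a local section of $\operatorname{hol}$. We have to show that $s(U)$ is open.

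A point of $\mathcal L(\mathcal T)$ near $g$ has linear holonomy close to $\rho$ and conjugate to $\rho$. Since $SO(d)$ is compact, the conjugating element can be taken close to the identity. Hence this point is $g_z$ for some $z$ near $z_0$.

Now let $\mathcal T'$ be another triangulation of the same metric. A cocycle for $\mathcal T$ or $\mathcal T'$ induces a cocycle with the same form $A_z$ on a common subdivision. By Lemma 1.6 for that subdivision, the sections defined by $\mathcal T$ and $\mathcal T'$ agree near $x_0$. So the preimage of $s(U)$ contains a neighborhood of $g$ in $\mathcal L(\mathcal T')$. The same argument applies at every point of $s(U)$, which is therefore open.

Suppose that two shapes have no disjoint neighborhoods. They are then limits of two sequences of metrics, each on a fixed triangulation, with termwise equal shapes. The corresponding isometries subconverge to an isometry of the limits, which again induces the trivial outer automorphism of $\Gamma$. Thus $C$ is Hausdorff.

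Finally, the volume is a polynomial in every chart. Since $C$ is connected, it is the same polynomial everywhere. ∎

### 1.5. Examples

**Type cones.** Let $g$ come from a regular cell decomposition of $M$ into convex polytopes $P_1,\dots,P_m$, glued along facets by isometries. Its *type cone* $T$ consists of the collections $(P_i')$, taken up to translations, such that $P_i'$ has the normal fan of $P_i$ and identified edges have equal lengths. This is a relatively open convex polyhedral cone under Minkowski addition.

The $P_i'$ are glued by isometries with the same linear parts as before. So all these metrics have the same cone angles and the same bundle $E$. Subdivide barycentrically, using the average of the vertices of each face. The edge vectors are then linear in $(P_i')$, and we obtain a linear map $T\to H$ under which $V=\sum\operatorname{vol}P_i'$. For the double of a polytope, $T$ is a type cone in the sense of [FI17].

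**Simplicial metrics.** Let $d\ge3$, and let all cone angles of $\mathcal T$ be less than $2\pi$. Then $z(uv)$ is fixed by the rotation about each $(d-2)$-simplex containing $uv$, so it is a multiple of $z_0(uv)$. The cocycle condition makes all the factors equal. Hence the cone angles locally determine the edge lengths up to scaling.

**Borromean rings.** Take a box with sides $a,b,c$ and fold every face along a midline. Choose the midlines parallel on opposite faces, and in three different directions for the three pairs of faces. This gives Thurston's metric on $S^3$ with angle $\pi$ along the Borromean rings.

The rings have lengths $2a,2b,2c$. Each has a neighborhood that is the product of a circle with the tip of a doubled quadrant. Cut off an isosceles corner of the quadrant before doubling. This replaces the ring by two parallel circles of angle $3\pi/2$, and the modified tube can be rotated freely.

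Let $u,v,w\in\mathbb C$ be the small non-zero vectors joining the new circles in the three cross-sections. The translation part of the holonomy is linear in $(a,b,c,u,v,w)$. The singular locus is a link, so these metrics are neither doubles nor boundaries of convex polytopes.

**Symmetric powers.** A cone-metric on $S^2$ induces one on $\operatorname{Sym}^nS^2=\mathbb{CP}^n$, with angle $\pi$ along the discriminant. This example is due to Gromov. See [Pan09] for it and for other metrics on $\mathbb{CP}^n$.

## 2. Mixed volumes

### 2.1. The Hessian of the volume

The *mixed volume* $V(x_1,\dots,x_d)$ is the symmetric multilinear form on $H$ with $V(x,\dots,x)=V(x)$. The Hessian of $V$ at $x_0$ is the quadratic form
$$q(x)=d(d-1)\,V(x,x,x_0,\dots,x_0).$$

**Theorem 2.1.** *At the class of every cone-metric with cone angles at most $2\pi$, the Hessian of the volume on $H$ is non-degenerate and has exactly $1+b_2(M)$ positive eigenvalues.*

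*Proof.* Let $x=[z]$ and $A=A_z$. Expanding $\det(I+tA)$ gives
$$q(x)=\int(\operatorname{tr}A)^2-\operatorname{tr}(A^2).$$
View $A$ as a $\Lambda^1$-valued form. Then
$$|c(A)|^2=(\operatorname{tr}A)^2+\sum_{i<j}(A_{ij}-A_{ji})^2=(\operatorname{tr}A)^2+|A|^2-\operatorname{tr}(A^2),$$
so $q(x)=-Q(A)$.

Write $\Pi A=sI+S+W$, with $S$ symmetric and trace-free and $W$ skew. Lemma 1.4 yields
$$q(x)=\operatorname{vol}(M)\big(d(d-1)s^2+|W|^2-|S|^2\big)-\|A'\|^2. \tag{6}$$
By (5), the map $x\mapsto(\Pi A,A')$ is well defined and injective. Every parallel endomorphism $R$ occurs as $A_z$, namely for $z=Rz_0$. Hence $H$ is the direct sum of the space of parallel endomorphisms and the subspace $\{\Pi A=0\}$.

Formula (6) shows that $q$ is positive definite on the span of $I$ and the parallel skew endomorphisms. It is negative definite on a complementary subspace orthogonal to this span. Corollary 1.3 finishes the proof. ∎

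**Corollary 2.2.** *Let $b_2(M)=0$. Then $V^{1/d}$ is concave on every segment in $H$ that consists of classes of metrics in $C$. The concavity is strict unless the segment is radial.*

*In particular, inequality (1) holds on every type cone, with equality only if the two glued manifolds are similar.*

*Proof.* Let $x$ be a point of the segment and $y$ its direction. By Theorem 2.1 at $x$ and the reverse Cauchy–Schwarz inequality,
$$V(y,x,\dots,x)^2\ge V(x)\,V(y,y,x,\dots,x),$$
with equality only if $y$ is proportional to $x$. This is the required sign of the second derivative of $V^{1/d}$.

Inequality (1) follows by homogeneity. In the case of equality the segment is radial. After rescaling to unit volume we get a path of shapes on which $\operatorname{hol}$ is constant. By Theorem 1.7 this path is constant. ∎

### 2.2. Alexandrov–Fenchel inequalities

In this subsection $b_2(M)=0$. A *representative* of $[z]\in H$ is an $E$-valued form in $A_z+B$. We regard it as a field of endomorphisms of $E$.

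**Definition 2.3.** A class is *positive* with respect to $g$ if it has a bounded, symmetric, uniformly positive definite representative. The positive classes form a convex cone $\mathcal K\subset H$ containing $x_0$.

**Lemma 2.4.** *Every class has a bounded symmetric representative. Consequently, $\mathcal K$ is open.*

*Proof.* On $\operatorname{st}(uv)$, the field $z(uv)$ is the gradient of the function $\ell_{uv}(p)=\langle z(uv),p-m\rangle$, where $m$ is the midpoint of $uv$. The constants $\ell_{uv}+\ell_{vw}-\ell_{uw}$ form a simplicial 2-cocycle. As $b_2(M)=0$, we can make them vanish by adding constants to the $\ell_{uv}$.

Choose a partition of unity $\chi_w$, subordinate to the open stars of the vertices, with bounded first and second derivatives on $M^\circ$. It can be built from smooth functions of the squared distances to the centers of small conical balls. On $\operatorname{st}(u)$ put $f_u=\sum_w\chi_w\ell_{uw}$, with $\ell_{uu}=0$. Then $f_u-f_v=\ell_{uv}$.

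By (4), the fields $\operatorname{grad}f_u-Y_u$ patch together to a bounded field $X$ with bounded derivative. By (F2), $A_z+\nabla X=\operatorname{Hess}f_u$ is a representative of the required kind. ∎

**Theorem 2.5.** *Let $x_3,\dots,x_d\in\mathcal K$. Then the form $V(\cdot,\cdot,x_3,\dots,x_d)$ on $H$ has signature $(+,-,\dots,-)$ and is positive on $\mathcal K$. Thus, for $x\in H$ and $y\in\mathcal K$,*
$$V(x,y,x_3,\dots,x_d)^2\ \ge\ V(x,x,x_3,\dots,x_d)\,V(y,y,x_3,\dots,x_d),$$
*with equality if and only if $x$ is a multiple of $y$.*

*Proof.* Denote the mixed discriminant by $\det(A_1,\dots,A_d)$. Up to a constant factor it is the wedge product of the $E$-valued forms $A_i$. Suppose that $A_1\in B$, that $A_2\in L^2$ is closed, and that the other $A_i$ are closed and bounded. Then $A_2\wedge\dots\wedge A_d$ is closed and lies in $L^2$, so
$$\int\det(A_1,\dots,A_d)=0. \tag{7}$$
Hence mixed volumes are integrals of mixed discriminants of any representatives, provided all but two of these are bounded. This proves the positivity on $\mathcal K$.

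Let $S_i$ be a representative of $x_i$ as in Definition 2.3. For $t\in[0,1]$ put
$$S_i^t=(1-t)I+tS_i,\qquad \Phi_t(A)=\det(A,I,S_3^t,\dots,S_d^t).$$
We use Alexandrov's inequality for mixed discriminants, with its equality case [Ale38; Sch14, Section 5.5]. It says that a non-zero symmetric matrix $A$ with $\Phi_t(A)=0$ satisfies $\det(A,A,S^t_3,\dots,S^t_d)<0$. By compactness there are $c_1,c_2>0$, independent of $t$ and of the point of $M$, such that
$$\det(A,A,S_3^t,\dots,S_d^t)\le c_1\Phi_t(A)^2-c_2|A|^2 \tag{8}$$
for all symmetric $A$.

Let $B_s$ be the closed subspace of symmetric endomorphism fields in $B$. Let $L_0^2$ be the space of $L^2$ functions with mean zero. By (7), $\Phi_t$ maps $B_s$ to $L_0^2$. Integrating (8) and using (7) again, we get
$$c_2\|A\|^2\le c_1\|\Phi_tA\|^2\quad\text{for }A\in B_s. \tag{9}$$

We claim that $\Phi_0=\frac1d\operatorname{tr}$ is onto. Given $f\in L_0^2$, Theorem 1.2 provides $\xi_k\in\mathcal D$ with
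$$\|d\xi_k\|^2+\|\delta\xi_k-f\|^2=\|D\xi_k-f\|^2\to0.$$
The components $X_k$ of degree one satisfy $dX_k\to0$ and $\delta X_k\to f$. By (2), $\nabla X_k$ converges. Its limit lies in $B_s$ and has trace $-f$, which proves the claim. By (9) and the method of continuity, $\Phi_1\colon B_s\to L_0^2$ is onto as well.

Now let $x\ne0$ satisfy $V(x,x_0,x_3,\dots,x_d)=0$, and let $A$ be a symmetric representative of $x$. Then $\Phi_1A\in L_0^2$. After subtracting an element of $B_s$ we may assume $\Phi_1A=0$. By (8) and (5),
$$V(x,x,x_3,\dots,x_d)\le-c_2\|A\|^2<0 .$$
So the form is negative definite on the orthogonal complement of the positive vector $x_0$. ∎

### 2.3. The examples, continued

**Type cones.** On a type cone, the mixed volume is the sum of the classical mixed volumes of the cells. If the cells are rectangular boxes, then the forms $A_z$ are diagonal, and the whole type cone maps into $\mathcal K$.

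The bound on the angles is needed even for boxes. An L-shaped hexagon made of the rectangles $a\times c$, $a\times e$ and $b\times c$ has area $ac+ae+bc$. The area equals $1$ at $(a,b,c,e)=(1,0,0,1)$ and at $(0,1,1,0)$, and equals $3/4$ at the midpoint. Perturb these points to positive values, multiply the hexagon by $[0,1]^{d-2}$, and take the double. This gives a sphere with an angle $3\pi$ for which (1) fails.

**Borromean rings.** Splitting a cone point removes the area $|u|^2/2$ from the cross-section. Therefore
$$V=abc-a|u|^2-b|v|^2-c|w|^2 .$$
For small $u,v,w$, the Hessian of this cubic in nine real variables has one positive and eight negative eigenvalues.

**Symmetric powers.** Here $V=\operatorname{area}^n/n!$. The two positive directions are scaling and multiplication by a phase.

## 3. Hyperbolic geometry

### 3.1. The canonical metric

Let $C_1\subset C$ be the space of shapes of volume one. By Theorem 1.7, its tangent space at $g$ is $H/(\mathbb Rx_0+\mathfrak gx_0)$, where $\mathfrak g$ is the Lie algebra of $G$. Identify this quotient with the $q$-orthogonal complement of $\mathbb Rx_0+\mathfrak gx_0$. By (6), the form $-q$ is positive definite there. This defines the *canonical Riemannian metric* on $C_1$, for every $M$.

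### 3.2. Real hyperbolic structures

Let $b_2(M)=0$. Each form in Theorem 2.5 identifies $\mathcal K/\mathbb R_+$ with an open convex subset of hyperbolic space. This gives a family of hyperbolic metrics near $g$ in $C_1$.

The form $V(\cdot,\cdot,x_0,\dots,x_0)$ is also positive on every type cone containing $g$, being a sum of mixed volumes of cells. So the image of the type cone becomes a convex hyperbolic polyhedron. For the double of a polytope $P$, this is the construction of [FI17] with reference bodies $(P,\dots,P)$.

In dimension three these structures extend to all of $C_1$.

**Theorem 3.1.** *Let $d=3$ and $b_2(M)=0$. Then $\operatorname{hol}$ lifts to a local homeomorphism $C\to H$, and all $x,y,w$ in its image satisfy*
$$V(x,w,y)^2\ge V(x,x,y)\,V(w,w,y),\qquad V(x,w,y)^3\ge V(x)V(w)V(y).$$
*For every $y$ in the image, the form $V(\cdot,\cdot,y)$ makes $C_1$ a real hyperbolic manifold.*

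*Proof.* The group $G$ is finite. Let $\widehat C$ be a component of
$$\{(s,x)\in C\times H:\operatorname{hol}(s)=Gx\}.$$
It is a finite covering of $C$. Its image $\Omega\subset H$ is connected, open, and invariant under scaling. By Theorem 2.1, the form $V(\cdot,\cdot,y)$ has signature $(+,-,\dots,-)$ for each $y\in\Omega$.

For $x,y\in\Omega$ put $\alpha=V(x,x,y)$ and $\beta=V(x,y,y)$. The signatures at $x$ and at $y$ give
$$\alpha^2\ge V(x)\beta,\qquad\beta^2\ge V(y)\alpha .$$
Where $\alpha,\beta>0$, it follows that
$$\alpha^3\ge V(x)^2V(y),\qquad\beta^3\ge V(x)V(y)^2. \tag{10}$$
So the set $\{\alpha>0,\ \beta>0\}$ is both open and closed in $\Omega\times\Omega$. It contains the diagonal. Hence (10) holds everywhere.

In particular, $\Omega$ lies in one component of the positive cone of $V(\cdot,\cdot,y)$. This gives $V(x,w,y)>0$ and the first inequality of the theorem. The second follows from the first and (10).

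If $(s,x)$ and $(s,\gamma x)$ both lie in $\widehat C$, then (10) gives
$$\tfrac13\operatorname{tr}\gamma\cdot V(x)=V(x,x,\gamma x)\ge V(x),$$
so $\gamma$ is the identity. Thus $\widehat C=C$. Projecting $\Omega$ radially to the hyperboloid $V(x,x,y)=1$ gives the hyperbolic structure. ∎

### 3.3. Complex hyperbolic structures

**Theorem 3.2.** *Let $d=2n$, and let $H^2(M;\mathbb R)$ be spanned by a class with non-zero $n$-th power, as for $M=\mathbb{CP}^n$. Then $H$ is a complex vector space, and*
$$V=V(x_0)\,h^n$$
*for a Hermitian form $h$ of signature $(+,-,\dots,-)$. Up to a constant factor, the canonical metric on $C_1$ is locally isometric to complex hyperbolic space.*

*Proof.* By Corollary 1.3, the parallel 2-forms are the multiples of one non-degenerate form $\kappa$. Let $J$ be the corresponding skew endomorphism. Then $J^3$ is parallel and skew, hence a multiple of $J$. After scaling, $J^2=-I$. So $J$ acts on $H$ as a complex structure, and the identity component of $G$ is $\{e^{tJ}\}$.

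For $z\in Z$, the 2-form $\kappa_z=\kappa(A_z\cdot,A_z\cdot)$ is constant on each simplex, and its restrictions to common faces agree. It is therefore closed, and
$$[\kappa_z]=h(z)[\kappa]\in H^2(M;\mathbb R)$$
for a quadratic form $h$ with $h(z_0)=1$. Integrating $\kappa_z^n=\det A_z\cdot\kappa^n$ gives $V=V(x_0)h^n$. This identity shows that $h$ descends to $H$. The form $h$ is invariant under $e^{tJ}$, so it is Hermitian.

The hyperplane $\ker dV(x_0)$ is the orthogonal complement of $x_0$ for both real quadratic forms $h$ and $q$. On this hyperplane $q=2nV(x_0)h$. By Theorem 2.1, $h$ is non-degenerate of real positive index two, that is, of complex positive index one.

By Theorem 1.7, a neighborhood of $g$ in $C_1$ is an open subset of $\{h=\mathrm{const}\}/\{e^{tJ}\}$, which is complex hyperbolic space. The above relation between $q$ and $h$ holds at each point of this level set, so the two metrics are proportional. ∎

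### 3.4. Questions

**Problem 3.3.** Let $d\ge4$ and $b_2(M)=0$. Do the Alexandrov–Fenchel inequalities hold for arbitrary shapes in $C$, as they do for $d=3$? We do not know this even for shapes in a single type cone.

**Problem 3.4.** Describe the metric completion of $C_1$. When is its volume finite? Does Theorem 3.2 produce lattices that do not come from $n=1$?

**Problem 3.5.** For $d=4$, the total curvature $\sum_F(2\pi-\alpha_F)\operatorname{area}(F)$, where $\alpha_F$ is the cone angle at the triangle $F$, is a quadratic form on $H$. For doubles of polytopes it is a quermassintegral, up to a factor. Does it have positive index one for every cone-metric on $S^4$ with angles at most $2\pi$?

## 4. Related work

### 4.1. Surfaces and polyhedral Kähler manifolds

Twisted cocycles were used as coordinates by Thurston [Thu98], and for $n=1$ Theorem 3.2 is his signature theorem. That theorem is revisited in [FI17b]. Petrunin observed that Cheeger's theorem forces a nonnegatively curved polyhedral $\mathbb{CP}^n$ to have unitary holonomy; see [Pan09]. This observation is the first step in our proof of Theorem 3.2.

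### 4.2. Rigidity of cone-manifolds

Bochner arguments for deformations with fixed cone angles go back to Hodgson and Kerckhoff [HK98]. Euclidean cone 3-manifolds with angles at most $\pi$ were studied by Porti and Weiss [PW07]. For angles less than $2\pi$ in dimension three, Mazzeo and Montcouquiol [MM11] proved that angle-preserving infinitesimal deformations preserve the links of the vertices. The use of Clifford multiplication in Stoker's problem comes from Wang and Xie [WX22]. Our argument can be seen as a linearized form of that method, in which no index theorem is needed.

### 4.3. The Hodge index theorem

Closed symmetric $E$-valued 1-forms are Codazzi tensors, whose Bochner formula in the smooth case is classical [BE69]. In Section 2.2 they play the role of closed $(1,1)$-forms, and $\mathcal K$ plays that of the Kähler cone. The scheme of choosing a pointwise primitive representative is taken from the Kähler proofs of the Alexandrov–Fenchel inequalities [Gro90]. Deformation of the reference bodies is a device of Hilbert and Alexandrov [Ale38]. In our singular setting, the estimate (9) takes the place of elliptic regularity.

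## Appendix. Proof of Cheeger's theorem

The method is separation of variables on cones, as in [Che83, Che86].

Call $\varphi\in L^2$ *admissible* if $D\varphi\in L^2$ on $M^\circ$. Call it *approximable* if there are $\xi_k\in\mathcal D$ with $\xi_k\to\varphi$ and $D\xi_k\to D\varphi$ in $L^2$. By (2), the $\xi_k$ then converge in $H^1$, and $\|\nabla\varphi\|=\|D\varphi\|$. So Theorem 1.2 follows from the next statement.

**Lemma A.1.** *Every admissible form is approximable.*

*Proof.* Both properties are preserved under multiplication by Lipschitz functions. We prove, by induction on $n\le d$, that an admissible form is approximable if its support misses the $(d-n-1)$-skeleton. For $n=1$ this is mollification.

Let $n\ge2$. By a partition of unity we may assume that $\varphi$ is supported near an interior point of a $(d-n)$-simplex. There $M$ is modelled on $\mathbb R^{d-n}\times K$, where $K$ is the cone over a spherical complex $L$. Denote by $y$ the coordinate in $\mathbb R^{d-n}$, by $r$ the radius in $K$, and by $L^\circ$ the part of $L$ that corresponds to $M^\circ$. By scaling, the induction hypothesis applies to all admissible forms on the model with compact support in $\{r>0\}$.

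We may assume that $\varphi$ is supported in $\{r<1\}$. After mollifying in $y$, we may also assume that its $y$-derivatives are in $L^2$. Then $D_K\varphi\in L^2$, where $D_K$ is the part of $D$ tangent to $K$.

*The operator on the link.* Trivialize $\Lambda$ along the rays. Let $\nu=\partial_r$, and let $e_1,\dots,e_{n-1}$ be a local orthonormal frame on $L^\circ$. Put
$$P_0=\sum_a\nu e_a\nabla_{e_a},\qquad P=P_0+\frac{n-1}2 .$$
The usual computations in polar coordinates show that $P$ is symmetric on $C_c^\infty(L^\circ;\Lambda)$ and that
$$P\nu=-\nu P,\qquad P_0^2+(n-2)P_0=\nabla^*\nabla. \tag{11}$$

The operator $P$ is essentially self-adjoint. Indeed, let $\xi,P\xi\in L^2(L^\circ)$. Take $f(y,r)\in C_c^\infty(\{r>0\})$ with $\int f^2\,dy\,dr=1$. The form $f\xi$ is admissible, so by induction it is an $H^1$-limit of test forms $\varphi_k$. The sections $\int f\varphi_k\,dy\,dr$ lie in $C_c^\infty(L^\circ;\Lambda)$ and converge to $\xi$ in $H^1$.

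Next, the spectrum of $P$ misses the interval $(-\frac12,\frac12)$. For $n\ge3$ this follows from (11), which gives
$$\|P\xi\|^2=\sum_a\big\|\nabla_{e_a}\xi-\tfrac12\nu e_a\xi\big\|^2+\frac{(n-1)(n-2)}4\|\xi\|^2 .$$
For $n=2$ the link is a circle of length $\alpha\le2\pi$. The forms of even degree in the directions of $K$ make up a trivial flat bundle, on which $\nu e_1$ is a parallel complex structure. On this bundle $P$ has the eigenvalues $\frac12+\frac{2\pi k}{\alpha}$, $k\in\mathbb Z$. They avoid the interval because $\alpha\le2\pi$. By (11), the spectrum on the forms of odd degree is the opposite one.

*Decay at $r=0$.* The function $\psi(r)=r^{(n-1)/2}\varphi(\cdot,r,\cdot)$ takes values in $L^2(\mathbb R^{d-n}\times L^\circ)$. It satisfies
$$\psi'-\frac1rP\psi=F,\qquad F=-r^{(n-1)/2}\nu D_K\varphi,$$
and both $\psi$ and $F$ are square integrable in $r$. Use the spectral representation of $P$. For a spectral value $\lambda\ge\frac12$,
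$$\psi_\lambda(r)=-\int_r^1(r/s)^\lambda F_\lambda(s)\,ds .$$
For $\lambda\le-\frac12$, the homogeneous solution $r^\lambda$ is not square integrable near $0$. Therefore
$$\psi_\lambda(r)=\int_0^r(r/s)^\lambda F_\lambda(s)\,ds .$$
The Cauchy–Schwarz inequality now gives
$$\|\psi(r)\|^2\le r\log(1/r)\,\|F\|^2\quad\text{for } r\le1/e.$$

*Cutting off.* Let $\chi_N(r)$ equal $1$ for $r\ge\exp(-e^N)$ and $0$ for $r\le\exp(-e^{2N})$, and let it be affine in $\log\log(1/r)$ in between. Then
$$\|\chi_N'\varphi\|^2=\int(\chi_N')^2\|\psi(r)\|^2\,dr\le\frac{\|F\|^2}{N}.$$
Hence $\chi_N\varphi\to\varphi$ and $D(\chi_N\varphi)\to D\varphi$. Each $\chi_N\varphi$ is approximable by induction, and so is $\varphi$. ∎
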